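\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\Prob}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hm}{\operatorname{hm}}
\newcommand{\Cond}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title[Speed of convergence for critical percolation]
{Speed of convergence for critical percolation.\\
I. Cardy's formula with optimal error.\\
II. Rotation of three arms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the speed of convergence in Cardy's formula for critical site
percolation on the triangular lattice of mesh $\delta$. In every lattice
polygon the formula holds exactly once the conformal map is replaced by a
quasiconformal one, whose dilatation is concentrated near the boundary.
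Consequently the error is $O(\delta^{1/2})$ in arbitrary domains and
$O(\delta)$ in rectangles and in Carleson's triangle, and these orders are
optimal. For parallelograms we identify the term of order $\delta$.
The proof rests on a cancellation of three-arm probabilities under rotations.
\end{abstract}

\maketitle

\section{Introduction}

We study the error in Cardy's formula \cite{Cardy} for critical site
percolation on the triangular lattice with mesh $\delta$. First we show that
in any lattice polygon Smirnov's observable is described by a quasiconformal
map onto the equilateral triangle, which is nearly conformal away from the
boundary. As corollaries we find the optimal order of the error. It is
$\delta^{1/2}$ for arbitrary domains, $\delta\log(1/\delta)$ for smooth ones,
and $\delta$ when the marked points are convex corners. For parallelograms we
also compute the term of order $\delta$. Then we prove the local estimate
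behind these results. Background on percolation can be found in
\cite{Grimmett,Nolin}, and on conformal maps in \cite{Pom}.

Smirnov \cite{Sm} proved that certain separation probabilities $H_j$ converge
to harmonic functions. He remarked without proof that the speed is a power of
$\delta$, and that the exponent can be taken to be $2/3$. Power laws were
established by Binder, Chayes and Lei \cite{BCL} for very general domains, with
an unspecified exponent, and by Mendelson, Nachmias and Watson \cite{MNW} for
piecewise analytic domains. The latter reach every exponent below $2/3$ for a
rectangle, below $1/3$ for an analytic boundary, and below $1/6$ in general.
To our knowledge these are the best bounds so far. Recent work on Cardy's
formula for other models, such as \cite{OAI}, addresses a different question.
Simulations by Ziff \cite{Ziff} suggest a correction of order $\delta$, which
can be absorbed by displacing the boundary.

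The number $2/3$ is the three-arm exponent. We shall see that it is the true
exponent for the functions $H_j$ inside the domain. Crossing probabilities
converge faster, and the following heuristic explains why. Three arms issuing
from a site have probability about $\delta^{2/3}$, and their winding is
roughly Gaussian with variance $\frac23\log(1/\delta)$, cf.\ \cite{WW}. So if
the local picture at the site is rotated, the $s$-th Fourier coefficient of the
probability should be of order $\delta^{(2+s^2)/3}$. The defect of
holomorphicity of the observable involves only the modes $|s|\ge2$. It should
therefore be much smaller than $\delta$, leaving the boundary as the main
source of error.

To turn this into a proof we compare two scales whose ratio is large but fixed.
The lattice symmetries select the right modes exactly, so convergence to
SLE$_6$ is needed only without a rate. In the continuum the modes are computed
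from a diffusion of six points on the boundary of an annulus. This uses annulus
SLE$_6$ \cite{Zhan,Dub} and the known relation between multiple radial SLE and
Dyson's Brownian motion \cite{Cardy2,HL}. The exploration of interfaces from
scale to scale is modelled on \cite{GPS}. Throughout we use the loop
representation of Khristoforov and Smirnov \cite{KhS}. The kernel in
Section~\ref{sec:straight} is a variant of the elliptic kernel of \cite{MNW}.

\subsubsection*{Setup and notation}
A \emph{polygon} is a Jordan domain $\Omega$ whose closure is a union of
lattice triangles. Its sites, including those on the boundary, are
independently blue or yellow with probability $\frac12$. Paths use only edges
of these triangles, and $S\leftrightarrow S'$ means that a blue path joins $S$
to $S'$. We write $[ab]$ for a closed counterclockwise boundary arc,
$d(z)=\dist(z,\partial\Omega)$, and $\hm(z,\cdot)$ for harmonic measure.
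A \emph{marked} polygon has three boundary sites $u_1,u_2,u_3$ in
counterclockwise order. Indices are taken modulo $3$, and
$A_j=[u_{j+1}u_{j-1}]$.

Put $\tau=e^{2\pi i/3}$ and $\omega=e^{\pi i/3}$, and let one lattice direction
be horizontal. Let $\Delta$ be the triangle with vertices $\tau^j$, and
$\phi:\Omega\to\Delta$ the conformal map with $\phi(u_j)=\tau^j$.
A \emph{quad} $Q$ is a Jordan domain with four boundary points
$u_1,\dots,u_4$, and its \emph{targets} are $[u_4u_1]$ and $[u_2u_3]$. Its
\emph{potential} $v$ minimizes the Dirichlet integral among functions equal to
$0$ on one target and $1$ on the other. The minimum is the conductance
$\Cond(Q)$. Cardy's value
$$\Pi(Q)=|\phi(u_4)-\tau|/\sqrt3$$
is a smooth function of $\log\Cond(Q)$ with positive bounded derivative. For a
lattice quad, $P(Q)$ is the probability of a blue path between the targets.

Join all boundary sites of a polygon to an extra vertex $\infty$. The dual of
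the resulting triangulation is trivalent, and we call its faces \emph{cells}.
Given an even number of midpoints of dual edges, called \emph{disorders},
a \emph{configuration} is a set of half-edges having odd degree exactly at the
disorders. It consists of loops and of paths which \emph{link} the disorders in
pairs. Configurations are always sampled uniformly. Adding a fixed dual path,
or \emph{route}, modulo $2$ moves a disorder or removes two, and preserves the
uniform measure. A disorder at a boundary site $a$ is placed on the edge dual
to $a\infty$. When all disorders are of this kind, the configuration is the set
of interfaces of percolation with alternating exterior colours.

We fix any $\lambda\in(\frac32,\frac53)$ and put
$W(z)=(1+d(z)/\delta)^{-\lambda}$. Constants $c,C$ may depend on $\lambda$, and
on a domain only when that domain is held fixed.

\section{Quasiconformal invariants}

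Let $\Omega$ be a marked polygon and $T$ one of its triangles. As in \cite{Sm},
let $Q_j(T)$ be the event that a simple blue path from $A_{j+1}$ to $A_{j-1}$
separates $T$ from $A_j$, and let $H_j(T)=\Prob(Q_j(T))$. Theorem~1 of
\cite{Sm} says that $H_j$ converges to the barycentric coordinate $h_j$ of
$\phi$, defined by $\phi=\sum\tau^jh_j$ and $\sum h_j=1$.

Following \cite{KhS}, place disorders at $u_1,u_2,u_3$ and at the midpoint of
an edge $e$. Let $\hat H_j(e)$ be the probability that $e$ is linked to $u_j$,
and put $F(e)=\sum_j\tau^j\hat H_j(e)$. When the fourth disorder is at a site
$a\in A_j$, this becomes
\begin{equation}\label{eq:bv}
F(a)=\tau^{j-1}+(\tau^{j+1}-\tau^{j-1})\,
\Prob\big([au_{j-1}]\leftrightarrow A_{j-1}\big).
\end{equation}
At an endpoint of $A_j$ the fourth disorder is understood to lie just on the
$A_j$ side of the marked one. It is proved in \cite{KhS} that for every
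triangle, with counterclockwise unit side vectors $\eta_e$,
\begin{equation}\label{eq:hol}
\sum_{e\subset\partial T}F(e)\,\eta_e=0 .
\end{equation}
The proof groups configurations which differ only at one dual vertex, and uses
only planarity. So \eqref{eq:hol} also holds conditionally on the
configuration away from $T$. It holds at the outer triangles $ab\infty$ as
well, where it says that $F(ab),F(a),F(b)$ form an equilateral triangle.

The two definitions are related as follows. By adding a route, $\hat H_j(e)$ is
the probability that the percolation interface from $u_{j+1}$ to $u_{j-1}$
leaves a free route from $u_j$ to $e$. The triangles which such routes reach
are those separated from $A_j$ by the blue crossing closest to $A_j$. Hence
$\hat H_j(e)=\Prob(Q_j(T)\cup Q_j(T'))$, where $T,T'$ share the side $e$.
By \cite[Lemma 2.1]{Sm}, the sum $\Theta(T)$ of
$\Prob(Q_j(T')\setminus Q_j(T))$ over the three neighbours $T'$ does not depend
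on $j$, and each term is a three-arm probability. Thus
\begin{equation}\label{eq:theta}
H_j(T)=\tfrac13\sum_{e\subset\partial T}\hat H_j(e)-\tfrac13\Theta(T).
\end{equation}

\begin{thm}\label{thm:qc}
Every marked polygon admits a quasiconformal homeomorphism
$f:\overline\Omega\to\overline\Delta$ with $f(u_j)=\tau^j$ and the following
properties, where $C$ depends only on $\lambda$.
\begin{enumerate}
\item[(i)] Its dilatation satisfies $K_f\le1+CW$.
\item[(ii)] $f(a)=F(a)$ at every unmarked boundary site $a$.
\item[(iii)] If $e$ is a side of the triangle with centre $z$, then
$$|F(e)-f(z)|\le C\,\frac{\delta}{d(z)}\,\dist(f(z),\partial\Delta).$$
\end{enumerate}
\end{thm}

By (ii) and \eqref{eq:bv}, every lattice quad satisfies the exact identity
$P(Q)=\Pi(f(Q))$. So (i) bounds the error in Cardy's formula.

\begin{cor}[Arbitrary domains]\label{cor:all}
Let $Q$ be a lattice quad, and $R$ the least diameter of a curve in it joining
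two opposite sides. Then
$$|P(Q)-\Pi(Q)|\le C(\delta/R)^{1/2}$$
with an absolute constant $C$. The exponent $1/2$ cannot be increased.
\end{cor}

Now fix a quad $Q$ bounded by finitely many $C^2$ arcs meeting at interior
angles in $(0,2\pi)$. Lattice quads $Q_\delta$ are \emph{$M$-approximations} of
$Q$ if corresponding sides are within uniform distance $M\delta$, up to
parametrization. Let $\vartheta$ be the largest angle at a marked point, where
a smooth point has angle $\pi$. Put
$$\eps(\delta)=\begin{cases}\delta,&\vartheta<\pi,\\
\delta\log(1/\delta),&\vartheta=\pi,\\
\delta^{\pi/\vartheta},&\vartheta>\pi.\end{cases}$$

\begin{cor}[Piecewise smooth domains]\label{cor:smooth}
For all $M$-approximations,
$$|P(Q_\delta)-\Pi(Q)|\le C(Q,M)\,\eps(\delta).$$
This order is optimal for every $Q$: for some $M$ there are $M$-approximations
with $|P(Q_\delta)-\Pi(Q)|\ge c\,\eps(\delta)$ for all small $\delta$.
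\end{cor}

With the same definitions for three marked points, we obtain the exact speed
in Smirnov's theorem inside the domain.

\begin{cor}[Smirnov's functions]\label{cor:H}
Uniformly on compact subsets of the domain,
$$\hat H_j=h_j+O(\eps(\delta)),\qquad
H_j=h_j-\tfrac13\Theta+O(\eps(\delta)),\qquad \Theta\asymp\delta^{2/3}.$$
In particular, $h_j-H_j\asymp\delta^{2/3}$ if $\vartheta<3\pi/2$.
\end{cor}

When the sides follow lattice directions, one can say more.

\begin{thm}[Straight sides]\label{thm:straight}
Let the mesh be $1$.
\begin{enumerate}
\item[(a)] In a lattice triangle $abc$ of side $N$, uniformly over sites
$x\in[bc]$,
$$\Prob\big([bx]\leftrightarrow[ca]\big)=|xb|/N+O(1/N).$$
\item[(b)] Let $Q$ be a lattice parallelogram with $N\times N'$ sites, marked at
its vertices, with $N'/N$ bounded above and below. Let $Q^+$ have the same
angles and side lengths $N+1$ and $N'+1$. Then
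$$P(Q)=\Pi(Q^+)+O(N^{-3/2}).$$
\end{enumerate}
\end{thm}

Part (a) is optimal if $x$ ranges over the whole side, since the left side is
then a step function with $N$ steps. In (b) the quad $Q$ itself has side
lengths $N-1$ and $N'-1$. So the effective boundary lies exactly one lattice
row outside.

\begin{rem}
We do not know whether the exponent $3/2$ in (b) is optimal. The heuristic in
the Introduction suggests that $5/3$ can be replaced by $2$. This would not
change any of the rates above, since any $\lambda>1$ suffices for the
Corollaries.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:qc}}

We take $\delta=1$. The proof uses Theorem~\ref{thm:local}, which is proved
independently in Section~\ref{sec:local}.

Define $f_0$ on $\partial\Omega$ by $f_0(u_j)=\tau^j$ and $f_0=F$ at the other
sites, with $f_0\circ\phi^{-1}$ affine on the image of each edge. This map is
monotone. For an arc $I$ let $|I|$ and $\nu(I)$ be the lengths of $\phi(I)$ and
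$f_0(I)$, divided by $\sqrt3$. An arc is \emph{whole} if it is a union of edges.

Let $N_j(S)$ be the increasing event that two disjoint blue paths join $S$ to
$A_{j+1}$ and $A_{j-1}$ respectively. By Menger's theorem, $N_j(S)$ occurs if
and only if $S$ is connected to each of these arcs and stays connected to their
union after the deletion of any one site.

\begin{lem}[Two arms]\label{lem:two}
{\rm(a)} For a whole arc $I\subset A_j$ we have $\nu(I)\ge\Prob(N_j(I))$, with
equality if neither endpoint is marked. If exactly one endpoint $u_k$ is
marked, then $\nu(I)=\Prob(I\leftrightarrow A_k)$.

{\rm(b)} Let $U$ be an edge-connected union of closed triangles, and let $e,e'$
be sides of triangles in $U$. With the fourth disorder at $e$, let $E(U)$ be
the event that the paths from $u_1,u_2,u_3$ all meet $U$. Then for every $j$
$$\tfrac12|F(e)-F(e')|\le\Prob(E(U))\le\Prob(N_j(U)).$$
\end{lem}

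\begin{proof}
(a) By duality, the change of the probability in \eqref{eq:bv} along $I$ is the
probability that $I$ is joined to $A_{j-1}$ in blue and to $A_{j+1}$ in yellow.
Reveal the blue path closest to $u_{j+1}$ and exchange colours beyond it, as in
\cite{ADA,Sm}. This gives $\Prob(N_j(I))$. Replacing the value at a marked
endpoint by the vertex of $\Delta$ increases the increment. The last formula
then follows from \eqref{eq:bv} and duality.

(b) Add a route in $U$ from $e$ to $e'$. If the path from some $u_k$ misses
$U$, it links two marked points both before and after. The partner of the
fourth disorder is then unchanged, which proves the first inequality.

On $E(U)$ stop the three paths when they first meet $U$, and call them
$\gamma_1,\gamma_2,\gamma_3$. Fix a possible pair
$(\gamma_{j+1},\gamma_{j-1})$. There is a route from $u_j$ to $e$ which avoids
this pair until it reaches $U$ and then stays in $U$. Adding it shows that the
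pair has the same probability in the model with disorders at $u_{j\pm1}$ only.
That model is percolation with yellow exterior along $A_j$ and blue exterior
elsewhere. The blue cells along $\gamma_{j\pm1}$ contain a blue path from
$A_{j\mp1}$ to $U$. These two paths are disjoint, since the route separates
them. Sum over the pairs.
\end{proof}

\begin{lem}[Robust connections]\label{lem:robust}
Let $z\in\Omega$, and let $J_1,J_2,J_3$ be whole arcs with
$\hm(z,J_i)\ge\epsilon$. There are an edge-connected union $U$ of triangles,
containing $B(z,\frac34d(z))$ and an edge of $J_1$, and an increasing event
$\mathcal G$ with $\Prob(\mathcal G)\ge c(\epsilon)$, such that on $\mathcal G$
the following hold after the deletion of any one site:
\begin{enumerate}
\item[(a)] some blue cluster meets all three arcs;
\item[(b)] every blue path from $U$ to $\overline{\partial\Omega\setminus J_1}$
lies in a cluster meeting $J_1$.
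\end{enumerate}
\end{lem}

\begin{proof}
Write $d=d(z)$. Lemma~\ref{lem:curve} gives curves $\eta_i\subset B(z,Cd)$ from
$z$ to $J_i$, at inner distance at least $cd$ from
$\partial\Omega\setminus J_i$. We may assume that they avoid the sites.

If $d$ is below a large constant, let $U$ consist of the triangles meeting the
disc or one of the curves. Let $\mathcal G$ be the event that its boundedly
many sites are all blue. The claims follow because an edge-connected union of
triangles stays connected when a site is deleted.

Otherwise put $r=cd/10$. Stop each curve when it first comes within distance
$r$ of $\partial\Omega$, and complete it by a segment to the nearest boundary
point. Let $U$ consist of the triangles meeting the disc or $\eta_1$. Colour
the whole lattice and take a square grid of mesh $r/100$. Let $\mathcal G$ be
the event that every $3\times1$ rectangle of the grid in $B(z,2Cd)$ has two
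disjoint long blue crossings. By Lemma~\ref{lem:rsw},
$\Prob(\mathcal G)\ge c(\epsilon)$.

After the deletion of a site the crossings still form a net. Along it we can
follow $\eta_i$ within distance $r/10$ and then go around its endpoint. Such a
walk must meet $\partial\Omega$. The first boundary site it meets is at inner
distance less than $cd$ from the original curve, so it lies on $J_i$. Starting
three walks at one point near $z$ gives (a). A path as in (b) meets the net
within distance $r/10$ of its starting point, and we start the walk there.
\end{proof}

By reflection and Koebe's theorem, $\phi$ is a power map up to bounded
distortion near each boundary site. Hence, for neighbouring boundary edges
$e,e'$ and the centre $z$ of any triangle,
\begin{equation}\label{eq:geom}
|e|\asymp|e'|,\qquad |e|\le C\dist(\phi(z),\phi(e)).
\end{equation}

\begin{lem}[Doubling]\label{lem:double}
If $I,J$ are adjacent arcs with $|I|=|J|$, then $\nu(I)\le C\nu(J)$.
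\end{lem}

\begin{proof}
We first prove that $\nu(I)\le C(A)\nu(J)$ for whole arcs satisfying
$|I|+\dist(\phi(I),\phi(J))\le A|J|$. Splitting at the marked points, we may
assume $I\subset A_j$ and $J\subset A_k$. Put $t=|J|$. If $t$ is bounded below,
apply Lemma~\ref{lem:robust}(a) at $\phi^{-1}(0)$ to $J,A_{k+1},A_{k-1}$. This
gives $\nu(J)\ge\Prob(N_k(J))\ge c$.

Let $t$ be small. By \eqref{eq:geom} there are whole arcs $J_1,J_2$ of length
comparable to $t$, one on each side of $I\cup J$, which together span an arc
$\hat I$ of length $O(t)$. It contains at most one marked point. If it contains
one, we choose $J_1,J_2$ on different sides of that point. The arcs
$J,J_1,J_2$ have harmonic measure at least $c(A)$ from a common point. Let
$\mathcal G$ be the corresponding event. On $\mathcal G$, after any deletion,
the cluster meeting $J$ contains a path from $J_1$ to $J_2$. Every path from
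$I$ to $\partial\Omega\setminus\hat I$ must meet this path.

If $\hat I$ contains no marked point, then $j=k$ and Menger's criterion gives
$N_j(I)\cap\mathcal G\subset N_j(J)$. Suppose that $\hat I$ contains $u_l$.
On $\{I\leftrightarrow A_l\}\cap\mathcal G$ the arc $J$ is connected to $A_l$,
and after any deletion it is connected to both arcs ending at $u_l$. So
$N_k(J)$ occurs. Moreover $\nu(I)\le\Prob(I\leftrightarrow A_l)$. In both cases
the FKG inequality and Lemma~\ref{lem:two}(a) give $\nu(J)\ge c\,\nu(I)$.

Now let $I,J$ be arbitrary adjacent arcs of length $t$. If an edge meeting
$I\cup J$ is much longer than $t$, then this edge and its neighbours cover
$I\cup J$. The densities of $\nu$ on them are comparable, by the first part.
Otherwise $I$ lies in a whole arc of length $O(t)$. Also $J$ contains either a
whole arc of length at least $t/3$, or a fixed fraction of one edge of length
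at least $t/3$. The first part applies again.
\end{proof}

Thus $f_0\circ\phi^{-1}$ is uniformly quasisymmetric. Extend $f_0$ to $\Omega$
by the Douady--Earle extension (Lemma~\ref{lem:de}). It is a quasiconformal
diffeomorphism with uniformly bounded dilatation. Put
$\rho(z)=\dist(f_0(z),\partial\Delta)$. For an interior site $x$ define
$$\psi(x)=\sum_{k=0}^5\omega^{2k}F(e_k),\qquad
e_k=\text{the edge from $x$ to $x+\omega^k$}.$$

\begin{lem}[Interior estimates]\label{lem:int}
Let $z$ be the centre of a triangle, $d=d(z)$ and $\rho=\rho(z)$. For sides
$e,e'$ of any triangle meeting $B(z,d/2)$, and any site $x$ in this disc,
$$|F(e)-f_0(z)|\le C\rho,\qquad |F(e)-F(e')|\le C\rho/d,\qquad
|\psi(x)|\le C\rho\,d^{-\lambda}.$$
\end{lem}

\begin{proof}
Put $t=\dist(\phi(z),\partial\Delta)$. Take the interval of length $t$ centred
at the point of $\partial\Delta$ nearest to $\phi(z)$, and let $J\subset A_j$
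be the smallest whole arc covering its preimage. Then $\hm(z,J)\ge c$, and
$|J|\le Ct$ by \eqref{eq:geom}. Since $f_0$ is quasiconformal, $f_0(J)$ lies
within distance $C\rho$ of $f_0(z)$. In particular $\nu(J)\le C\rho$.

Apply Lemma~\ref{lem:robust} with all three arcs equal to $J$. By its part (b),
$N_j(U)\cap\mathcal G\subset N_j(J)$. So Lemma~\ref{lem:two} and the FKG
inequality give $\Prob(E(U))\le C\rho$. The set $U$ contains an edge $e''$ of
$J$, and $F(e'')$ is within $C\nu(e'')$ of $f_0(e'')$ by \eqref{eq:hol}. The
first estimate follows from Lemma~\ref{lem:two}(b). It implies the other two
when $d$ is bounded.

For large $d$, condition on the configuration outside the lattice disc of
radius $d/8$ around the site in question. The conditional values of $\psi$ and
$F(e)-F(e')$ vanish unless all three paths reach this disc, which implies
$E(U)$. Now apply Theorem~\ref{thm:local}.
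\end{proof}

\begin{lem}[Smoothing]\label{lem:smooth}
On $\{d>C\}$ there is a smooth function $\tilde F$ such that, for $e$ a side of
the triangle containing $z$,
$$|\tilde F(z)-F(e)|\le C\rho/d,\qquad
|\dbar\tilde F|\le C\rho\,d^{-1-\lambda},\qquad
|D^2\tilde F|\le C\rho\,d^{-2}.$$
\end{lem}

\begin{proof}
By \eqref{eq:hol} there is a function $G$ on the sites with
$G(y)-G(x)=F(xy)(y-x)$. Extend it affinely to each triangle. Then
\begin{equation}\label{eq:G}
F(e)=\partial G+\bar\eta_e^{\,2}\,\dbar G\quad\text{on each triangle},\qquad
\sum_{T\ni x}\dbar G|_T=\psi(x).
\end{equation}
The second identity is Stokes' formula on the hexagon around $x$. By the first,
$\dbar G$ and $\partial G-F(e)$ are $O(\rho/d)$ near $z$. Let
$1\le r\le d/8$, and let $\varphi$ be supported in $B(z,2r)$ with
$|\varphi|\le r^{-2}$ and $|D^2\varphi|\le r^{-4}$. Replacing $\varphi$ by its
piecewise affine interpolant and using the second identity, we get
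\begin{equation}\label{eq:weak}
\Big|\int\varphi\,\dbar G\Big|\le C\rho\,(d^{-\lambda}+r^{-2}d^{-1}).
\end{equation}

Let $\chi_r$ be a radial mollifier at scale $r$, and $F_r=\chi_r*\partial G$.
Then $\dbar F_r=\partial\chi_r*\dbar G$. Further,
$\chi_r-\chi_{2r}=\partial\dbar p$ for a compactly supported radial function
$p$, so $F_r-F_{2r}=\partial^2p*\dbar G$. Hence both $r|\dbar F_r|$ and
$|F_r-F_{2r}|$ are bounded as in \eqref{eq:weak}. Summing over dyadic $r$ gives
$|F_r(z)-F(e)|\le C\rho/d$. Finally, glue the functions $F_{2^k}$ by a Whitney
partition of unity, using $F_{2^k}$ where $d/64\le2^k\le d/8$. The bound on
second derivatives follows because the oscillation of $\partial G$ in
$B(z,d/2)$ is $O(\rho)$.
\end{proof}

\begin{lem}\label{lem:match}
As $d(z)\to\infty$, uniformly over all marked polygons,
$$|\tilde F-f_0|+d\,|D\tilde F-Df_0|+d\,|\dbar f_0|=o(\rho),\qquad
d\,|\partial f_0|\ge c\rho .$$
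\end{lem}

\begin{proof}
Take any sequence of polygons and points $z$ with $d(z)\to\infty$. Precompose
both maps with a Riemann map of the disc sending $0$ to $z$, and postcompose
with $w\mapsto(w-f_0(z))/\rho(z)$. Along a subsequence the rescaled triangles
converge to a triangle, wedge or half-plane $\Delta_\infty$. By
Lemma~\ref{lem:de} the maps $f_0$ converge locally in $C^1$ to a quasiconformal
map $\hat f$ onto $\Delta_\infty$, which is the Douady--Earle extension of its
boundary values. By Lemmas~\ref{lem:int} and~\ref{lem:smooth} the maps
$\tilde F$ converge locally in $C^1$ to a holomorphic map $\hat F$ into
$\overline{\Delta_\infty}$, and
$$|\hat F-\hat f|\le C\dist(\hat f,\partial\Delta_\infty).$$
So $\hat F$ has the boundary values of $\hat f$, except possibly at the point
which $\hat f$ sends to $\infty$. If $\Delta_\infty$ is bounded, single out any
boundary point instead.

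Identify both domains with the upper half-plane, putting this point and its
image at infinity. Then $\operatorname{Im}\hat F$ is a nonnegative harmonic
function vanishing on the real line. Hence $\hat F$ is affine, and it is not
constant. So $\hat f$ has the boundary values of the conformal map $\hat F$,
and $\hat f=\hat F$. The lower bound is Koebe's theorem.
\end{proof}

Choose $C_1$ large. Take a smooth cutoff $\chi$, equal to $0$ on
$\{d\le C_1\}$ and $1$ on $\{d\ge2C_1\}$, with $|\nabla\chi|\le C/C_1$. Put
$f=(1-\chi)f_0+\chi\tilde F$. By Lemma~\ref{lem:match},
$|f-f_0|\le\rho/2$, and on $\{d\ge C_1\}$ we have $|\partial f|\ge c\rho/d$
and $|\dbar f|\le\frac12|\partial f|$. Thus $f$ is a local diffeomorphism into
$\Delta$ which equals $f_0$ near the boundary. It is proper, hence a covering,
hence a homeomorphism. Property (ii) holds by construction. Properties (i) and
(iii) follow from Lemma~\ref{lem:smooth} where $d\ge2C_1$. Elsewhere they
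follow from the bounded dilatation and Lemma~\ref{lem:int}. \qed

\subsection{Proof of the Corollaries}

If $\tilde v$ equals $0$ and $1$ on the targets of a lattice quad $Q$, then
\begin{equation}\label{eq:test}
\Cond(f(Q))\le\int|\nabla(\tilde v\circ f^{-1})|^2
\le\int(1+CW)|\nabla\tilde v|^2 .
\end{equation}
The same holds for the other pair of sides, whose conductance is the
reciprocal. So every upper bound below comes with a matching lower bound.

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Map $Q$ conformally onto a rectangle with short side $1$. Taking $\tilde v=v$
in \eqref{eq:test} bounds $|\log\Cond(f(Q))-\log\Cond(Q)|$ by a constant times
the mean of $W$ over the rectangle. As $\lambda>1/2$, it suffices to show that
$\{d<r\}$ occupies a fraction $O((r/R)^{1/2})$ of the rectangle.

Cover the rectangle by boxes of size $\ell\asymp1$ and, near each corner, by
boundedly many boxes of each small dyadic size $\ell$. Each box can be taken at
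distance comparable to $\ell$ or more from the corners. At the centre of a box
of size $\asymp1$ both long sides have harmonic measure at least $c$, so
$d\ge cR$ there by Lemma~\ref{lem:curve}. By Koebe's distortion theorem,
$d\ge cR\ell^4$ at the centre of a box of size $\ell$. Apply
Lemma~\ref{lem:area} to the Riemann map based at this centre. It shows that the
area of $\{d<r\}$ in the box is at most
$C\ell^2\min\{1,(r/R\ell^4)^t\}$, where $t>1/2$. The sum over dyadic $\ell$ is
$O((r/R)^{1/2})$.

For optimality, take a parallelogram of unit size with a macroscopic slit three
rows wide, and put $u_1$ at the end of the slit. Attach one triangle to the
outside of an edge of the target near $u_1$. This does not change the crossing
event. The flux of $v$ through that edge is of order $\delta^{1/4}$. Extend $v$
by its boundary value, and add a suitable multiple of a bump supported on the
two triangles at this edge. By Green's formula the energy drops by
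$c\delta^{1/2}$. So two quads with the same $P$ have Cardy values differing by
$c\delta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
The domain is Lipschitz, so the potential $v$ of $Q$ extends across the
boundary by a bi-Lipschitz reflection. Multiply the extension by a cutoff
vanishing within distance $M\delta$ of the target where $v=0$. Treat $1-v$ in
the same way at the other target. By Poincar\'e's inequality on discs of radius
$O(\delta)$ centred on the targets, these changes cost
$O(\int_{d<C\delta}|\nabla v|^2)$. The resulting $\tilde v$ is admissible for
$Q_\delta$, so \eqref{eq:test} gives
$$|\Cond(f(Q_\delta))-\Cond(Q)|\le C\int_\Omega W|\nabla v|^2 .$$
At distance $r$ from a corner of angle $\vartheta'$, we have
$|\nabla v|^2\asymp r^{\pi/\vartheta'-2}$ if the corner is marked, and
$|\nabla v|^2\asymp r^{2\pi/\vartheta'-2}$ otherwise \cite[Section 3.4]{Pom}.
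The integral of $W$ over the circle of radius $r$ is $O(\min\{r,\delta\})$.
So the right side is $O(\eps(\delta))$.

For the lower bound, let $\Gamma$ be the target ending at the marked point of
angle $\vartheta$, and say $v=0$ on $\Gamma$. Place discs of radius $k\delta$
with centres on $\Gamma$, spaced $3k\delta$ apart and at distance at least
$Ck\delta$ from the corners. Let $Q_\delta$ contain these discs and approximate
their union with $\Omega$ within a fixed multiple of $\delta$. Extend $v$ and
$\tilde v$ by zero across $\Gamma$.

Let $\beta_i$ be standard bumps in the discs, and let $q_i$ be the flux of $v$
through $\Gamma$ in the $i$-th disc. Then $\sum q_i^2\asymp\eps(k\delta)$. The
function $\beta=\sum q_i\beta_i$ has energy $O(\sum q_i^2)$, while Green's
formula gives $\int\nabla v\cdot\nabla\beta\le-c\sum q_i^2$. Use
$\tilde v+s\beta$ in \eqref{eq:test}, with $s>0$ small and fixed. By the
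Cauchy--Schwarz inequality,
$$\Cond(f(Q_\delta))\le\Cond(Q)-c\,\eps(k\delta)
+C\sqrt{\eps(\delta)\eps(k\delta)},$$
with constants independent of $k$. Since
$\eps(k\delta)\ge\frac12k^{1/2}\eps(\delta)$ for small $\delta$, a large fixed
$k$ gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:H}]
On the double cover of the domain branched at $z$, the two lifts of $A_j$ are
the targets of a quad. Its conductance is a smooth function of $\hm(z,A_j)$
with nonzero derivative. The map $f$ lifts to the double covers. The preceding
upper bound applies unchanged, because $|\nabla v|^2$ has only the integrable
singularity $|\cdot-z|^{-1}$ at the branch point. So the harmonic measures of
the sides of $\Delta$ from $f(z)$ and from $\phi(z)$ differ by
$O(\eps(\delta))$. These harmonic measures are smooth coordinates on $\Delta$,
whence $f(z)=\phi(z)+O(\eps(\delta))$. Now use Theorem~\ref{thm:qc}(iii), the
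identities $\sum\hat H_j=1$ and \eqref{eq:theta}, and Lemma~\ref{lem:arms}.
\end{proof}

\subsection{Proof for straight sides}\label{sec:straight}

We prove both parts of Theorem~\ref{thm:straight} together, with $\gamma=1$ in
case (a) and $\gamma=3/2$ in case (b). In (a) the points $u_1,u_2,u_3$ are the
vertices and $u_4=x$.

\emph{A priori bound.} Extend $\Psi=f\circ\phi^{-1}$ to the plane by
reflections. Let $z$ be the centre of a triangle, $w_1=\phi(z)$ and
$t=\dist(w_1,\partial\Delta)$. The map $\phi$ is a power map near the vertices,
up to bounded distortion. So by Theorem~\ref{thm:qc}(i) the mean of
$K_\Psi-1$ over $B(w_1,2^kt)$ is $O(2^{-ck})$ as long as $2^kt\le2$. Therefore
$$\int_{t<|w-w_1|<1}(K_\Psi-1)\,|w-w_1|^{-2}\le C .$$
By the length--area inequality, the image of this annulus has modulus at least
$\log(1/t)-C$. Hence $\Psi(B(w_1,t))$ has diameter $O(t)$, and
$\rho(z)\le Ct\le Cd(z)|\phi'(z)|$. Lemma~\ref{lem:int} now gives
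\begin{equation}\label{eq:apriori}
|F(e)-F(e')|\le C|\phi'|,\qquad |\psi|\le Cd^{1-\lambda}|\phi'| .
\end{equation}
This already proves (a) when $x$ is at bounded distance from a vertex, so we
exclude that case.

\emph{The extra row.} Let $\Omega^+$ be obtained by moving each side outwards
by one lattice row. From now on $\phi$ denotes the conformal map of $\Omega^+$,
which satisfies \eqref{eq:apriori} too. Let $u_4^+$ be the vertex of $\Omega^+$
corresponding to $u_4$ in case (b), and the boundary point nearest to $u_4$ in
case (a). We must show that $F(u_4)-\phi(u_4^+)=O(N^{-\gamma})$.

Away from the vertices, each boundary site $a$ of $\Omega$ is the apex of one
new triangle with base on $\partial\Omega^+$. Give its three sides the value
$F(a)$. Then \eqref{eq:hol} holds in all new triangles, and the values on
$\partial\Omega^+$ lie on the corresponding sides of $\Delta$. Relation
\eqref{eq:hol} means that on each triangle $T$ the values at the midpoints
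$m_e$ are interpolated by a holomorphic affine function $\hat F$. Its
derivative satisfies
\begin{equation}\label{eq:slope}
\eta_e^3\,\hat F'|_T=2i\sqrt3\;\dbar G|_T .
\end{equation}

\emph{The kernel.} Let $\Phi$ map the quad on $\Omega^+$ conformally onto a
rectangle, and put $g=(\Phi')^2/\phi'$. Near $u_4^+$ it behaves like a simple
pole, and we scale $\Phi$ so that the residue has modulus $1$. Along the sides,
$(\hat F-\phi)g\,dz=(\hat F-\phi)(d\Phi)^2/d\phi$ is real. Let $s$ be the
distance to the nearest vertex in case (b), and to $u_4^+$ in case (a). Then
\begin{equation}\label{eq:kernel}
|\phi'|\,|g^{(k)}|\le C(s/N)^\gamma s^{-2-k},\qquad 0\le k\le3 .
\end{equation}
In (b) this follows from the behaviour of $\phi$ and $\Phi$ at the corners,
whose angles are at most $2\pi/3$. In (a) the map $\phi$ is affine. By
reflection, $g$ is then an elliptic function of mean zero, with simple poles at
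the reflections of $u_4^+$ and residues of modulus $1$. This gives
\eqref{eq:kernel} uniformly in $x$.

Remove the triangles within a fixed distance of the four marked points, and
integrate $(\hat F-\phi)g\,dz$ over the boundary of what remains. The straight
parts contribute nothing to the imaginary part. By \eqref{eq:apriori} and
\eqref{eq:kernel}, the small contours around $u_1,u_2,u_3$ contribute
$O(N^{-\gamma})$. The fourth contributes
$\pm\vartheta_4|F(u_4)-\phi(u_4^+)|+O(N^{-\gamma})$, where $\vartheta_4$ is the
angle at $u_4^+$.

On the other hand, apply Cauchy's theorem in each triangle. On an interior edge
the two adjacent functions $\hat F$ agree at $m_e$, and
$$\int_e(z-m_e)g\,dz=\tfrac1{12}\eta_e^3g'(m_e)+O(\max_e|g'''|).$$
By \eqref{eq:slope} and \eqref{eq:G}, the contour integral is therefore a
constant times $\sum_y\psi(y)g'(y)$, up to the following errors:
$O(|\phi'||g'''|)$ per triangle, $O(|\phi'||g'|)$ per boundary site, and
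$O(N^{-\gamma})$ from the small contours. By \eqref{eq:apriori} and
\eqref{eq:kernel}, the sites with $s\asymp S$ contribute
$O(S^{-\lambda}(S/N)^\gamma)$ in total. Since $\lambda>\gamma$, the sum over
dyadic $S$ is $O(N^{-\gamma})$. \qed

\section{Rotation of three arms}\label{sec:local}

Let the mesh be $1$. Let $\Lambda_r$ be the union of the cells of the sites
$|x|\le r$, and $C_r$ its boundary. A \emph{local observable} is a finite sum
$X=\sum c_eF(e)$ with $\sum c_e=0$. Suppose that its edges lie in
$\Lambda_n\subset\Omega$. The law of the configuration $\zeta$ outside
$\Lambda_n$ does not depend on $e$. Let $X^\zeta$ be the same sum with $F(e)$
replaced by its conditional value given $\zeta$.

The number $X^\zeta$ depends only on the \emph{link data}: which edges leaving
$C_n$ are occupied, and how $\zeta$ links them to each other and to the $u_j$.
It vanishes unless all three $u_j$ are linked to $C_n$. Put
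$$M_X(n)=\sup|X^\zeta|,$$
where the supremum is over all marked polygons and all $\zeta$. This quantity
is nonincreasing in $n$.

\begin{thm}[Local estimates]\label{thm:local}
Let $\psi=\psi(0)$, and let $e,e'$ be sides of a triangle at the origin. Then
$$M_\psi(n)\le Cn^{-\lambda},\qquad M_{F(e)-F(e')}(n)\le C/n .$$
\end{thm}

The second bound shows that the derivative of the observable has the order
anticipated in \cite[Remark 4]{Sm}. We first treat the continuum problem.

\subsection{Proof for an annulus}

A \emph{marked annulus} is a doubly connected union of cells with three
disorders on each boundary component. Map it conformally onto
$\{e^{-p}<|w|<1\}$. Let $\theta=(\theta_1,\theta_2,\theta_3)$ and
$\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be the arguments of the outer and inner
disorders, listed counterclockwise. Its \emph{link probability} is the
probability that $\theta_j$ is linked to $\alpha_j$ for every $j$.

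\begin{lem}\label{lem:limit}
There is a continuous function $Z(p,\theta,\alpha)$ with the following
property. Suppose that uniformly bounded marked annuli, with mesh tending to
$0$, contain a fixed round annulus separating their boundary components, and
that their parameters tend to $(p,\theta,\alpha)$. Then their link
probabilities tend to $Z(p,\theta,\alpha)$. The function $Z$ is invariant under
simultaneous rotation of $\theta$ and $\alpha$, and tends to $0$ when two
points on one circle collide.
\end{lem}

\begin{proof}
Pass to a subsequence along which the uniformizing maps converge, and measure
distances in the coordinate $w$. By Wolff's lemma \cite[Section 2.2]{Pom}, a
set which is small in one of the coordinates $z,w$ is enclosed by a crosscut or
circle which is small in the other. So cells have vanishing diameter. By
Lemma~\ref{lem:rsw}, a monochromatic path from a given small set to a distance
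of order one is unlikely. This proves the statement about collisions.

Let $O=[\theta_2\theta_3]$ and $I=[\alpha_2\alpha_3]$, and call a curve from
$O$ to $I$ a \emph{cut}. On the link event, the path $\gamma$ from $\theta_1$
ends at $\alpha_1$ and avoids $O$, $I$ and some cut. Given such a $\gamma$, the
conditional probability is the crossing probability of the quad $Q(\gamma)$
between $O$ and $I$ in the complement of $\gamma$.

Fix a smooth cut $\eta$ and remove the cells meeting it. The main component of
what is left is simply connected and converges in the Carath\'eodory sense.
Consider a path from $\theta_1$ to $\alpha_1$ avoiding $O\cup I$ and a
neighbourhood of $\eta$, and let $k$ be the number of cells adjacent to it. Its
probability is $2^{-k}$ for the interface in the cut domain. It is $2^{-k-1}$
in the annulus, which has one more independent cycle.

By Lemma~\ref{lem:sle} the interface converges to chordal SLE$_6$ in the slit
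round annulus. The probability of touching a given boundary arc is a crossing
probability, so it converges to that of SLE$_6$. Since touching is a closed
condition, the indicator of avoiding $O\cup I$ converges jointly with the
curve. On that event $Q(\gamma)$ converges in the Carath\'eodory sense. Hence,
for every bounded continuous function $\chi$ of the curve which vanishes when
the curve is near $\eta$,
\begin{equation}\label{eq:cut}
\mathbb E[\chi(\gamma);\ \text{link}]\longrightarrow
\tfrac12\,\mathbb E_{\mathrm{SLE}_6}
\big[\chi(\gamma)\,\Pi(Q(\gamma));\ \gamma\cap(O\cup I)=\emptyset\big].
\end{equation}
The limit depends only on $(p,\theta,\alpha)$, $\eta$ and $\chi$.

Given $\epsilon>0$, choose finitely many cuts $\eta_i$ so that any curve at
distance $\epsilon$ from some cut is at distance $\epsilon/2$ from one of them.
Choose functions $\chi_i\ge0$ as above with $\sum\chi_i\le1$, and with equality
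for all such curves. For any other $\gamma$, a crosscut of $Q(\gamma)$ of
diameter $O(\epsilon)$ separates $O$ from $I$. Its conditional probability is
then uniformly small as $\epsilon\to0$. Summing \eqref{eq:cut} over $i$ and
letting $\epsilon\to0$ shows that the limit exists and depends only on the
parameters. Continuity follows by a diagonal argument.
\end{proof}

\begin{lem}[Fourier modes]\label{lem:modes}
For $p\ge2$ the function $\beta\mapsto Z(p,\theta,\alpha+\beta)$ is uniformly
within $Ce^{-\lambda p}$ of a trigonometric polynomial of degree one. If the
gaps between the points on each circle are at least $\epsilon$, then
$|\nabla Z|\le C(\epsilon)e^{-(\lambda-1)p}$.
\end{lem}

\begin{proof}
Discretize a round annulus and follow the path from $\theta_1$ until the
modulus has decreased by $t$, or until the path leaves a small fixed
neighbourhood. In the limit the latter has probability $o(t)$. By the Markov
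property and Lemmas~\ref{lem:limit} and~\ref{lem:sle}, $Z$ equals its
expectation at time $t$ under the evolution \eqref{eq:loewner}, up to $o(t)$.
So $Z$ is a viscosity solution of
$$\partial_pZ=3\,\partial_{\theta_1}^2Z
+\sum_{j\ne1}V_p(\theta_j-\theta_1)\partial_{\theta_j}Z
+\sum_jV_p^*(\alpha_j-\theta_1)\partial_{\alpha_j}Z .$$
The analogous equation holds for each of the six points. A test function
touching $Z$ satisfies all six inequalities, so $Z$ is a viscosity solution of
the average of the equations. This average is uniformly parabolic, with smooth
coefficients away from collisions. Hence $Z$ is a classical solution of
\begin{equation}\label{eq:pde}
\partial_pZ=(\mathcal L_\theta+\mathcal L_\alpha)Z+b_p\cdot\nabla Z,\qquad
|b_p|\le Ce^{-p}\quad(p\ge1),
\end{equation}
where
$$\mathcal L_\theta=\tfrac12\sum_j\partial_{\theta_j}^2+\nabla\log S\cdot\nabla,
\qquad S(\theta)=\prod_{j<k}\Big|\sin\frac{\theta_j-\theta_k}2\Big|^{1/3}.$$

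Let $P_t$ be the semigroup of $\mathcal L_\theta+\mathcal L_\alpha$, killed at
collisions, and put $\mu=\lambda-1<2/3$. We claim that
$\|P_t\|\le Ce^{-\mu t}$ in the supremum norm. Write
$\Sigma=\sum_{j<k}\sin^{-2}((\theta_j-\theta_k)/2)$. Direct computation gives
$$\sum_j\partial_{\theta_j}^2\log S=-\Sigma/6,\qquad
|\nabla\log S|^2=(\Sigma-4)/18 .$$
Thus $\mathcal L_\theta S=-S/3$, and for $3\mu/2<a<1$
$$\mathcal L_\theta S^a
=-S^a\big(\tfrac a3+\tfrac12a(1-a)|\nabla\log S|^2\big).$$
Since $S^a\Sigma\to\infty$ at collisions, the function $U=S^a+\epsilon_1$
satisfies $\mathcal L_\theta U\le-\frac\mu2U$ for small $\epsilon_1>0$. It is
bounded above and below. So each triple survives until time $t$ with
probability at most $Ce^{-\mu t/2}$, which proves the claim.

The drifts within a triple sum to zero and depend only on its gaps. So the
difference between the means of $\theta$ and $\alpha$ is a Brownian motion of
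variance $2t/3$, independent of the gaps and of the killing. Let $\varphi$ be
bounded and invariant under simultaneous rotation. Then
$\beta\mapsto P_t\varphi(\theta,\alpha+\beta)$ is the convolution of a function
bounded by $Ce^{-\mu t}\|\varphi\|$ with a wrapped Gaussian. The $s$-th Fourier
coefficient of that Gaussian is $e^{-s^2t/3}$. Hence this function is within
\begin{equation}\label{eq:gauss}
Ce^{-(\mu+4/3)t}\|\varphi\|
\end{equation}
of a trigonometric polynomial of degree one.

Write $Z_p=Z(p,\cdot,\cdot)$. It vanishes at collisions, so by It\^o's formula
$Z_p$ is the expectation of $Z_{p-1}$ under the killed diffusion of
\eqref{eq:pde}. By Girsanov's theorem, removing $b_p$ changes the law of this
diffusion over unit time by $O(e^{-p})$ in total variation. Thus
$Z_p=P_1Z_{p-1}+R_p$ with $\|R_p\|\le Ce^{-p}\|Z_{p-1}\|$. With
$k=\lfloor p\rfloor-1$ we obtain
$$Z_p=P_kZ_{p-k}+\sum_{j<k}P_jR_{p-j}.$$
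Gronwall's inequality gives $\|Z_p\|\le Ce^{-\mu p}$, and so
$\|R_p\|\le Ce^{-\lambda p}$. Applying \eqref{eq:gauss} to each term proves the
first assertion, since $\mu+4/3>\lambda$. The second is the interior gradient
estimate for \eqref{eq:pde}.
\end{proof}

Next we express the parameters of an annulus through its two boundary
components separately. Let $D$ be simply connected, with
$\dist(0,\partial D)\asymp R$. Let $K\subset B(0,Cr)$ be a continuum with
connected complement and diameter comparable to $r$. Let $g$ map $D$ onto the
unit disc, with $g(0)=0$ and $g'(0)>0$. Let $k$ map the exterior of $K$ onto
that of the disc, with $k(z)\sim\kappa z$ at infinity and $\kappa>0$. Put
$p^0=\log(\kappa/g'(0))$. Let $\theta^0$ and $\alpha^0$ be the arguments of $g$
and $k$ at the marked points.

\begin{lem}\label{lem:param}
If $R/r$ is large, the parameters of $D\setminus K$ are
$(p^0,\theta^0,\alpha^0)+O(r/R)$, up to simultaneous rotation.
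\end{lem}

\begin{proof}
Put $N=gk/(\kappa z)$. By Koebe's theorem, $N/g=1+O(r/|z|)$ for $|z|\gg r$, and
$N/(e^{-p^0}k)=1+O(|z|/R)$ for $|z|\ll R$. Let $w$ be the uniformizing map. The
function $\log(w/N)$ is single-valued. Its real part is $O(r/R)$ on the outer
boundary and $p^0-p+O(r/R)$ on the inner one. Its means over the two circles
agree, so $p=p^0+O(r/R)$.

By Laurent expansion, after a rotation of $w$ we have $\log(w/N)=O(r/R)$ for
$e^{1-p}\le|w|\le e^{-1}$. On $|w|=e^{-1}$ we have $|z|\ge cR$, so
$\log(w/g)=O(r/R)$ there. This function is purely imaginary on $|w|=1$.
Reflection and the maximum principle extend the bound to that circle. The inner
circle is treated in the same way.
\end{proof}

\subsection{Proof for the lattice}

Orientation-preserving symmetries $\sigma$ of the lattice act on local
observables by moving their edges.

\begin{lem}[Contraction]\label{lem:contr}
Let $X$ be a local observable with edges in $\Lambda_r$. Let $\sigma_l$ be
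symmetries with rotation angles $\beta_l$ and $|\sigma_l(0)|\le r$. Suppose that
$$\sum_l|a_l|\le2,\qquad \sum_la_le^{is\beta_l}=0\quad\text{for }s=0,\pm1 .$$
Then for large $L$ the observable $Y=\sum_la_l\,\sigma_lX$ satisfies
$$M_Y(Lr)\le(CL^{-\lambda}+o(1))\,M_X(r).$$
Here $C$ does not depend on $L$, and $o(1)\to0$ as $r\to\infty$ for fixed $L$,
uniformly in the other data.
\end{lem}

\begin{proof}
\emph{Exploring inwards.} Fix $\zeta$ outside $\Lambda_n$, where $n=Lr$. At
stage $i=1,2,\dots$ follow all paths entering $\Lambda_n$ until they leave it
again or first reach $C_R$, where $R=2^{-i}n$. Call their ends on $C_R$
\emph{tips}. The number of tips is odd and nonincreasing in $i$. Stop as soon
as there is one tip, or there are three tips at mutual distances at least
$\epsilon_0R$. We claim that, for a small absolute $\epsilon_0$,
\begin{equation}\label{eq:tail}
\Prob(\text{not stopped by stage }i)\le C\,i\,4^{-i}.
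\end{equation}

By Lemma~\ref{lem:arms}, five or more tips at stage $l$ have probability at
most $C4^{-l}$. Suppose that there are three tips, two neighbouring ones are
closer than $\epsilon_0R$, and all survive the next stage. Consider the cells
along one of these two paths, on the side facing the other. They contain a
monochromatic path of unexplored cells from the gap between the two tips to
distance $R/4$. By Lemma~\ref{lem:rsw} this has conditional probability at most
$1/4$ if $\epsilon_0$ is small. Summing over the last stage with five or more
tips proves \eqref{eq:tail}.

If we stop with one tip, or with three tips which are not linked outside to
$u_1,u_2,u_3$, the conditional value of $Y$ is zero. Otherwise the unexplored
cells around the origin form a simply connected domain $D\supset\Lambda_R$,
with three marked points at the tips. The rest of the unexplored graph is
attached to $D$ by bridges, which are vacant by parity. So the conditional law
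is that of the model in $D$.

\emph{Exploring outwards.} To evaluate $X$ in $D$, follow all paths leaving
$\Lambda_r$ until they return or first reach $C_{r'}$, where $r'=2^kr$ and
$k=1,2,\dots$. Use the same stopping rule, so that \eqref{eq:tail} holds for
$k$. We run this exploration only while $r'\le R/\ell_0$, with $\ell_0$ a large
constant. In this range its law does not depend on $D$.

If it stops with one tip, the conditional value of $X$ is zero. If it stops
with three, let $K$ be the union of $\Lambda_r$ and the explored cells, with
holes filled. Then $D\setminus K$ is a marked annulus. The link data on $C_r$
are determined by the exploration and by the links in $D\setminus K$. They give
the value zero unless the $j$-th outer point is linked to the $(j+m)$-th inner
point for all $j$ and some $m$ modulo $3$. Let $Z_m(D,K)$ be the probability of
this event, and $c_m$ the resulting value of $X$. Then $|c_m|\le M_X(r)$, and
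$c_m$ depends only on the outward exploration.

For $\sigma_lX$ we use the image of this exploration under $\sigma_l$. It has
the same coefficients $c_m$, with $\sigma_lK$ in place of $K$. Hence the stages
$(i,k)$ contribute to $Y^\zeta$ the expectation of
\begin{equation}\label{eq:sum}
\sum_mc_m\sum_la_lZ_m(D,\sigma_lK).
\end{equation}
By \eqref{eq:tail}, the event that the two explorations do not both stop with
$2^{i+k}\le L/\ell_0$ has probability $O(L^{-\lambda})$. On it we bound the
conditional value of each $\sigma_lX$ by $M_X(r)$.

\emph{Cancellation.} Each of the three arcs of $\partial D$ has harmonic
measure at least $c(\epsilon_0)$ from $0$. Indeed, Brownian motion can reach
$C_R$ near a tip and then turn around it on a prescribed side. The same holds
for $K$ seen from infinity. So the gaps of $\theta^0$ and $\alpha^0$ are
bounded below. Replacing $K$ by $\sigma_lK$ preserves $p^0$ and $\theta^0$, and
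adds exactly $\beta_l$ to $\alpha^0$. Moreover
$e^{p^0}\asymp R/r'=L2^{-i-k}$. Lemmas~\ref{lem:limit} and~\ref{lem:param},
and the gradient bound of Lemma~\ref{lem:modes}, give
$$Z_m(D,\sigma_lK)=Z(p^0,\theta^0,\alpha^0+\beta_l)
+O\big((2^{i+k}/L)^\lambda\big)+o(1),$$
where $\alpha^0$ is relabelled according to $m$. For fixed $L$ the term $o(1)$
is uniform, by compactness and the sequential form of Lemma~\ref{lem:limit}.

The weights $a_l$ annihilate trigonometric polynomials of degree one. So by
Lemma~\ref{lem:modes} the sum \eqref{eq:sum} is at most
$(C(2^{i+k}/L)^\lambda+o(1))M_X(r)$ in modulus. Finally,
$\sum_{i,k}ik\,4^{-i-k}2^{\lambda(i+k)}$ converges, since $\lambda<2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Use Lemma~\ref{lem:contr} with an exponent slightly larger than $\lambda$. For
a suitable fixed $L$ and all large $r$, it gives
$M_Y(Lr)\le L^{-\lambda}M_X(r)$.

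Let $\sigma_l$ be the rotation by $l\pi/3$. Then
$\sigma_l\psi=\omega^{-2l}\psi$, so
$\psi=\frac16\sum_{l=0}^5\omega^{2l}\sigma_l\psi$. These weights satisfy the
hypotheses of the Lemma. Hence $M_\psi(Lr)\le L^{-\lambda}M_\psi(r)$, which
proves the first bound.

Now let $X=F(e)-F(e')$. Let $\bar X$ be the average of its lattice translates
with respect to a smooth bump of radius $r$. The Lemma applies to $X-\bar X$,
so
$$M_X(Lr)\le L^{-\lambda}M_X(r)+M_{\bar X}(Lr).$$
Fix $\zeta$ outside $\Lambda_{Lr}$. For $k=0,1,2$ let $\bar F_k$ be the
corresponding average of the conditional values of $F$ over edges of direction
$\omega^k$. Since $|F|\le1$, a bounded shift of the bump changes $\bar F_k$ by
$O(1/r)$. Averaging \eqref{eq:hol} gives $\sum\tau^{-k}\bar F_k=O(1/r)$.
Averaging $\psi$ and using the first bound gives
$\sum\tau^k\bar F_k=O(1/r)$. So the three $\bar F_k$ agree up to $O(1/r)$, and
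$M_{\bar X}(Lr)\le C/r$. Since $\lambda>1$, iteration gives $M_X(n)\le C/n$.
\end{proof}

\section{Appendix: Auxiliary estimates}

Here we state the known results used above, and prove a few standard variants.

\begin{lem}[Russo--Seymour--Welsh]\label{lem:rsw}
A sufficiently large rectangle of fixed shape has two disjoint long blue
crossings with probability at least $c$. An annulus with radii $r<R$ has a
monochromatic crossing with probability at most $C(r/R)^c$.
\end{lem}
See \cite{Grimmett,Nolin}, also for the FKG inequality.

\begin{lem}[Arms]\label{lem:arms}
{\rm(a)} Three disjoint arms, not all of one colour, join the vertices of a
triangle to distance $R$ with probability $\asymp R^{-2/3}$. The same holds
with prescribed macroscopic landing arcs.

{\rm(b)} Five disjoint arms, not all of one colour, cross an annulus with radii
$r<R$ with probability at most $C(r/R)^2$.

{\rm(c)} The bound in {\rm(b)} also holds for five disjoint paths of a
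configuration with one disorder inside the annulus.
\end{lem}
Part (a) is due to Du, Gao, Li and Zhuang \cite{DGLZ}, combined with Kesten's
separation of arms. For the latter, and for (b), see \cite{Nolin}.

To prove (c), restrict the configuration to the edges between cells of the
annulus. It is uniform among configurations with an odd number of crossings,
whereas percolation interfaces are uniform among those with an even number.
Follow the paths from the inner boundary in cyclic order until four crossings
are found. If a fifth exists, there is a route across the annulus avoiding the
explored part. Adding it is a measure-preserving bijection between the odd and
the even configurations with this explored part. In an even one, the four
interfaces and the route bound five sectors, each containing a monochromatic
arm. So (b) applies.

\begin{lem}[Scaling limit]\label{lem:sle}
Let uniformly bounded simply connected unions of cells, with mesh tending to
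$0$, converge in the Carath\'eodory sense together with their marked points.
Then crossing probabilities converge to Cardy's value. The interface between
two marked points, mapped to the disc, converges in law to chordal SLE$_6$,
uniformly and together with its driving function.

In a round annulus, SLE$_6$ started at $\theta_1$ and stopped on leaving a
small neighbourhood can be parametrized so that
\begin{equation}\label{eq:loewner}
\begin{gathered}
dp=-dt,\qquad d\theta_1=\sqrt6\,dB,\\
d\theta_j=V_p(\theta_j-\theta_1)\,dt\ \ (j\ne1),\qquad
d\alpha_j=V_p^*(\alpha_j-\theta_1)\,dt,
\end{gathered}
\end{equation}
where
$$V_p(x)=\cot\frac x2+4\sum_{k\ge1}\frac{\sin kx}{e^{2kp}-1},\qquad
V^*_p(x)=2\sum_{k\ge1}\frac{\sin kx}{\sinh kp}.$$
\end{lem}
For crossing probabilities see \cite[Theorem 1]{KhS}. For interfaces see
\cite{Sm,CN}, and \cite{KeS} for general domains in conformal coordinates. The
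last statement is \cite[Theorem 1.1]{Zhan}, together with the locality of
SLE$_6$ and the equivalence of its chordal and radial versions \cite{LSW}.

\begin{lem}[Douady--Earle \cite{DE}]\label{lem:de}
Every orientation-preserving homeomorphism of the circle has an extension to a
diffeomorphism of the disc with the following properties. The extension
commutes with M\"obius maps on both sides, and that of the identity is the
identity. It depends continuously on the boundary map, locally in $C^\infty$.
If the boundary map is quasisymmetric, the extension is quasiconformal, with
dilatation bounded in terms of the quasisymmetry constant.
\end{lem}

\begin{lem}\label{lem:curve}
Let $J$ be a boundary arc of a Jordan domain with $\hm(z,J)\ge\epsilon$, and
let $d=d(z)$. There is a curve from $z$ to $J$ in $B(z,Cd)$ whose inner
distance from $\partial\Omega\setminus J$ is at least $cd$. Here inner distance
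is the least diameter of a connecting curve in $\overline\Omega$, and the
constants depend only on $\epsilon$.
\end{lem}

\begin{proof}
Divide $J$ into thirds of equal harmonic measure. Brownian motion from $z$
exits through the middle third with probability at least $\epsilon/3$. By
Beurling's estimate it is unlikely to leave $B(z,Cd)$ first. Suppose that it
comes within inner distance $cd$ of $\partial\Omega\setminus J$. With
probability $1-O(c^{1/4})$ it then exits before moving a further distance
$\sqrt c\,d$. Such an exit cannot be in the middle third. Otherwise a set of
diameter $O(\sqrt c\,d)$ would separate an outer third from $z$, making its
harmonic measure $O(c^{1/4})$. So for small $c$ some Brownian path has the
required properties.
\end{proof}

\begin{lem}\label{lem:area}
There is $t>1/2$ such that, for every univalent $\varphi$ in the disc with
$|\varphi'(0)|=1$, the set $\{w:|\varphi'(w)|(1-|w|)<s\}$ has area at most
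$Cs^t$.
\end{lem}

\begin{proof}
Put $y=1-|w|$. By Koebe's theorem the set lies in $\{y\le Cs^{1/2}\}$. Its part
with $y\le s^{2/3}$ has area $O(s^{2/3})$. On the rest,
$|\varphi'|<y^{1/2}$. We use the classical bound on integral means,
cf.\ \cite[Chapter 8]{Pom}. The Laplacian of $|\varphi'|^{-a}$ equals
$a^2|\varphi''/\varphi'|^2|\varphi'|^{-a}$, and
$|\varphi''/\varphi'|\le6/(1-|w|^2)$. Hence the circular means of
$|\varphi'|^{-a}$ are $O(y^{-9a^2})$. Taking $a=1/36$, the set
$\{|\varphi'|<y^{1/2}\}$ has length $O(y^{1/144})$ on each circle. So
$t=145/288$ works.
\end{proof}

\end{document}
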